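\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathsf e}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}

\title[Inverse scattering from the cross section]{Inverse scattering from the differential cross section at fixed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
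We prove that in dimensions $n\ge3$ the modulus of the scattering amplitude at one energy determines the amplitude of a generic smooth Riemannian metric or potential, up to translation and complex conjugation. The energy is arbitrary, the competing scatterer is arbitrary, and no reference object or near field measurement is used. This gives global uniqueness from phaseless data for generic potentials under a support or sign condition, and a phaseless local rigidity theorem for generic conformally Euclidean metrics. The proof shows that the complex zero set of a generic far field is irreducible. We also prove that the cross section on any interval of energies determines, up to translation, every smooth compactly supported potential in $\R^3$ with a finite nonzero scattering length.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, and write $\e$ for the Euclidean metric on $\R^n$. A \emph{scatterer} is a pair $X=(g,V)$ consisting of a smooth Riemannian metric and a real bounded potential, with $g=\e$ and $V=0$ outside a compact set. The smallest such set is $\supp X$. For $k>0$ and $\omega\in\Sp$, let $u_X(x,\omega)$ solve
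\[
(-\Delta_g+V-k^2)u_X=0,\qquad u_X-e^{\i k\omega\cdot x}\ \text{outgoing}.
\]
We normalize the scattering amplitude by
\[
A_X(k,\theta,\omega)=\int_{\R^n}e^{-\i k\theta\cdot x}(\Delta+k^2)u_X(x,\omega)\,\d x,\qquad\theta\in\Sp .
\]
A scattering experiment measures the differential cross section, which is a known multiple of $|A_X|^2$. Two operations leave it unchanged. Translating $X$ by $x_0$ multiplies $A_X$ by $e^{-\i k(\theta-\omega)\cdot x_0}$. Replacing $A_X$ by $-\overline{A_X}$ reverses all phase shifts and keeps the scattering matrix unitary. The phase problem asks whether there are other ambiguities. We show that generically there are none.

Fix a compact convex set $\Omega\subset\R^n$ with nonempty interior. Let $\X$ be one of the following spaces of smooth scatterers supported in $\Omega$, with the $C^\infty$ topology:
\begin{enumerate}
\item[(a)] all potentials, with $g=\e$;
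\item[(b)] the nonnegative potentials, or the nonpositive ones, with $g=\e$;
\item[(c)] the conformally Euclidean metrics, with $V=0$;
\item[(d)] all metrics, with $V=0$.
\end{enumerate}
Each of them is a Baire space.

\begin{theorem}\label{thm1}
There is a dense $G_\delta$ set $\G\subset\X$ with the following property. Let $X\in\G$, let $k>0$, and let $\tilde X$ be any scatterer such that
\begin{equation}\label{data}
|A_{\tilde X}(k,\cdot,\cdot)|=|A_X(k,\cdot,\cdot)|
\end{equation}
on a nonempty open subset of $\Sp\times\Sp$. Then, for some $x_0\in\R^n$, either
\begin{equation}\label{alt}
A_{\tilde X}=e^{-\i k(\theta-\omega)\cdot x_0}A_X
\qquad\text{or}\qquad
A_{\tilde X}=-e^{-\i k(\theta-\omega)\cdot x_0}\,\overline{A_X}
\end{equation}
at this energy. The convex hull of $\supp\tilde X$ contains $x_0+\Omega$ in the first case and $x_0-\Omega$ in the second. In particular, if $\Omega$ is not centrally symmetric and $\supp\tilde X\subset\Omega$, then $A_{\tilde X}(k,\cdot,\cdot)=A_X(k,\cdot,\cdot)$.
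\end{theorem}

One set $\G$ serves all energies. The scatterer $\tilde X$ need not be generic, or close to $X$, or of the same type.

The known uniqueness theorems at fixed energy start from the complex amplitude. For potentials they are due to Novikov \cite{No88} and Ramm \cite{Ra88}. Mu\~noz-Thon and Stefanov \cite{MS26}, whose paper is our starting point, prove that it determines a conformally Euclidean metric among all nearby anisotropic ones. For related boundary problems, see \cite{CKSU26} at high frequency and the announcement \cite{OpenAI26} at frequency zero. Theorem~\ref{thm1} removes the phase from the data in such results.

\begin{corollary}\label{cor}
Let $X\in\G$. In \textup{(a)}, \textup{(c)} and \textup{(d)}, assume that $\Omega$ is not centrally symmetric and that $\supp\tilde X\subset\Omega$.
\begin{enumerate}
\item[(a)] Let $X=(\e,V)$ and $\tilde X=(\e,\tilde V)$. If \eqref{data} holds for one $k>0$, then $\tilde V=V$.
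\item[(b)] Let $X=(\e,V)$ with $V$ of one sign, and let $\tilde X=(\e,\tilde V)$ with $\tilde V$ of the same sign and any compact support. If \eqref{data} holds for one $k>0$, then $\tilde V$ is a translate of $V$.
\item[(c)] Let $X=(g,0)$ with $g$ conformally Euclidean. Fix $k>0$ and an integer $s>n/2+1$. If $\tilde X=(\tilde g,0)$ satisfies \eqref{data} and $\|\tilde g-g\|_{H^s}$ is small enough, then $\tilde g=\Phi^*g$ for a diffeomorphism $\Phi$ equal to the identity outside a ball.
\item[(d)] Let $X=(g,0)$ and $\tilde X=(\tilde g,0)$. If \eqref{data} holds for a set of $k$ with an accumulation point in $(0,\infty)$, then $\tilde g=\Phi^*g$ for such a $\Phi$.
\end{enumerate}
\end{corollary}

With an interval of energies, the genericity assumption can be replaced by an explicit one. For $V\in C_0^\infty(\R^3)$, we say that the scattering length is finite and nonzero if zero is neither an eigenvalue nor a resonance of $-\Delta+V$, and the constant $A_{(\e,V)}|_{k=0}$ is not zero. This holds for every $V\ge0$ which is not identically zero. For any $V\not\equiv0$, it holds for $\lambda V$ when $\lambda$ lies outside a discrete set.

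\begin{theorem}\label{thm2}
Let $V\in C_0^\infty(\R^3)$ be real, with a finite nonzero scattering length. Let $\tilde V$ be any real bounded compactly supported potential. If $V$ and $\tilde V$ have the same differential cross section for all $k$ in an interval, then $\tilde V$ is a translate of $V$.
\end{theorem}

The phase problem is classical; see \cite[Chapter~X]{CS89}. Most of the work on it concerns rotation invariant amplitudes. For those, Newton \cite{Ne68} and Martin \cite{Ma69} recovered the phase from unitarity under a smallness condition. Crichton \cite{Cr66} showed that unitarity alone is not enough, and Itzykson and Martin \cite{IM73} limited the ambiguity for entire amplitudes. Without symmetry, uniqueness has been obtained from additional measurements. These include the modulus of the total field at finite distance \cite{Kl14,No15}, the addition of known scatterers \cite{No16,ZG18}, and superpositions of two incident waves \cite{XZZ18}. We know of no earlier theorem that uses only the cross section and applies to nonsymmetric scatterers of arbitrary strength.

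Our method borrows from Fourier phase retrieval. There, irreducibility of the transform is known to imply uniqueness \cite{BS79,SH83}, and it can be enforced by adding an exposed point to the object \cite{FBD83}. Here the far field is defined only on a complex quadric, it depends nonlinearly on the scatterer, and the perturbations have to be small in $C^\infty$. We place tiny inclusions at the vertices of a polytope. They dominate the far field on a distant shell of the quadric, and this forces all components of the zero set to join there. For metrics the inclusions are chosen neutral, in the sense of \cite{Mi02}. The proof of Theorem~\ref{thm2} uses unitarity at low energy, in the spirit of \cite{Ne68,Ma69}, and the triple correlation argument of \cite{YI92}.

The results have three limitations. Theorem~\ref{thm1} is a Baire category statement, and we do not know whether it holds for every scatterer. We exclude the second alternative in \eqref{alt} only under a support or sign condition. For general anisotropic metrics at one energy we recover the scattering matrix, but we add nothing to \cite{MS26} on the passage from that matrix to the metric.

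\section{Proof of Theorem~\ref{thm1}}

\subsection*{Preliminaries}
Set $\gamma=|g|^{1/2}g^{-1}$ and $\rho=|g|^{1/2}$. Then $u=u_X$ solves $P_Xu=0$, where $P_X=-\diver\gamma\nabla+\rho(V-k^2)$. Write $A[\xi,\omega]=A(k,\xi/k,\omega)$ and $e_\xi=e^{-\i\xi\cdot x}$. Integration by parts gives
\begin{equation}\label{amp}
A_X[\xi,\omega]=\int\Big((\gamma-I)\nabla u\cdot\nabla e_\xi+\big(\rho V-k^2(\rho-1)\big)ue_\xi\Big)\,\d x .
\end{equation}
This is holomorphic on the quadric $Q_k=\{\xi\in\C^n:\xi\cdot\xi=k^2\}$. We always write $\eta=\Im\xi$. The equations of $Q_k$ are
\[
\Re\xi\cdot\eta=0,\qquad|\Re\xi|^2=k^2+|\eta|^2 .
\]
Thus the sets $\{|\eta|\le R\}$ in $Q_k$ are compact. The quadric retracts onto the real sphere, so it is simply connected. For a compact convex set $K$, let $h_K(\eta)=\max_{x\in K}x\cdot\eta$.

We use the following standard facts; see \cite[Chapters~3 and~4]{DZ19} and \eqref{amp}. We write $A_X$ also for the operator on $L^2(\Sp)$ with kernel $A_X(k,\cdot,\cdot)$.
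\begin{enumerate}
\item[(A1)] The scattering matrix $S_X=I-\i c_kA_X$ is unitary, where $c_k=\frac12k^{n-2}(2\pi)^{1-n}$. Moreover, $A_X(k,\theta,\omega)=A_X(k,-\omega,-\theta)$.
\item[(A2)] $A_X(k,\cdot,\cdot)$ extends holomorphically to $Q_1\times Q_1$ and is bounded there by $Ce^{C(|\theta|+|\omega|)}$.
\item[(A3)] If $\supp X\subset K$, then $|A_X[\xi,\omega]|\le C|\xi|e^{h_K(\eta)}$ for $\xi\in Q_k$ and $\omega\in\Sp$.
\item[(A4)] The outgoing inverse of $P_X$ maps $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$. Its bounds are locally uniform in $k>0$, and uniform under small $L^\infty$ changes of the coefficients in a fixed ball. The right side of \eqref{amp} is continuous in $(X,k,\omega,\xi)$.
\end{enumerate}
Note that $-\overline{A_X}$ also has the properties (A1) and (A2).

\subsection{Zeros of perturbed exponential sums}
Let $P\subset\R^n$ be a polytope with nonempty interior and vertices $a_1,\dots,a_N$. Assume that $P$ is simplicial, that is, every facet has exactly $n$ vertices. For $c_1,\dots,c_N\in\C$, set
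\[
E(\xi)=\sum_jc_je^{-\i\xi\cdot a_j},\qquad M(\xi)=e^{h_P(\eta)},\qquad
\Sigma_\tau=\{\xi\in Q_k:\tau\le|\eta|\le3\tau\}.
\]
Thus $M=\max_j|e^{-\i\xi\cdot a_j}|$.

\begin{lemma}\label{lemma1}
Given $P$ and $b\ge1$, there are $\delta,\tau_0>0$ with the following property. Let $0<k\le b$, $b^{-1}\le|c_j|\le b$ and $\tau\ge\tau_0$. Let $F$ be holomorphic on $Q_k$ and satisfy
\[
|F-E|\le\delta M\quad\text{on }\Sigma_\tau .
\]
Then $F\not\equiv0$, at most one irreducible component of $\{F=0\}$ meets $\{|\eta|\le2\tau\}$, and $F$ vanishes on that component to first order.
\end{lemma}

\begin{proof}
All constants depend only on $P$ and $b$, and $\tau$ is large. Set $p_j=|e^{-\i\xi\cdot a_j}|/M\in(0,1]$. For a set $J$ of vertices, let $E_J$ be the corresponding part of $E$, and let $W_J$ be the span of the differences of the vertices in $J$. We write $\eta=\eta_\parallel+\eta_\perp$ according to $\R^n=W_J\oplus W_J^\perp$.

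If $J$ does not lie in a facet, then $\max_{j\in J}(h_P(\eta)-a_j\cdot\eta)$ is positive on the unit sphere. Hence there is $\kappa>0$ such that
\begin{equation}\label{facet}
\text{the vertices with }p_j\ge e^{-\kappa|\eta|}\text{ lie in one facet.}
\end{equation}
In particular, they are affinely independent. When $\eta$ points into the interior of the normal cone of a vertex, one term of $E$ dominates. So $F\not\equiv0$ if $\delta<1/(2b)$.

\smallskip\noindent\emph{Step 1: the zero set near an approximate zero.}
There are $r\in(0,1)$ and $\delta_0\in(0,1/(2b))$ for which the following holds. Let $\xi_0\in\Sigma_\tau$ satisfy $|E(\xi_0)|\le\delta_0M(\xi_0)$. Let $f$ be holomorphic on $Q_k\cap B(\xi_0,1)$, with $|f-E|\le\delta_0M$. Then $f$ has a zero in $B(\xi_0,r/2)$, and its zeros in $B(\xi_0,r)$ lie on one connected manifold on which $f=0$ and $\d f\ne0$.

To see this, choose $j_0$ with $p_{j_0}(\xi_0)=1$. Since $|E(\xi_0)|\le M/(2b)$, there is $j_1\ne j_0$ with $|c_{j_1}|p_{j_1}\ge1/(2bN)$. Let $J=\{j:p_j(\xi_0)\ge e^{-\sqrt\tau}\}$. By \eqref{facet}, there is a bounded $v_0\in W_J$ with
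\[
v_0\cdot(a_{j_1}-a_{j_0})=1,\qquad v_0\cdot(a_j-a_{j_0})=0\quad\text{for the other }j\in J .
\]
At $\xi_0$ we have $\eta_\parallel=O(\sqrt\tau)$, so $|\xi_0\cdot\eta_\perp|\ge|\eta_\perp|^2\ge\tau^2/2$. Therefore
\[
v=v_0-\frac{\xi_0\cdot v_0}{\xi_0\cdot\eta_\perp}\,\eta_\perp
\]
is a bounded tangent vector to $Q_k$ at $\xi_0$. It has the same products with $W_J$ as $v_0$. It follows that
\[
\big|\partial_v\big(e^{\i\xi\cdot a_{j_0}}E\big)(\xi_0)\big|=|c_{j_1}|p_{j_1}+O(e^{-\sqrt\tau})\ge\frac1{4bN}.
\]
In $B(\xi_0,1)$, the quadric is a graph over its tangent space with second derivatives $O(1/\tau)$, and $e^{\i\xi\cdot a_{j_0}}f$ is uniformly bounded. For small $\delta_0$, Cauchy's estimates show that the latter function is $O(\delta_0)$ at $\xi_0$ and has $v$-derivative at least $1/(8bN)$ there. The implicit function theorem gives the claim, with $r$ chosen first and $\delta_0$ afterwards.

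Now set $\delta=\delta_0/4$, $q=\delta_0/(4Nb)$, and
\[
Z=\{\xi\in Q_k:\ \tfrac32\tau\le|\eta|\le\tfrac52\tau,\ |E|\le\delta_0M\}.
\]
By the claim with $f=F$, the zeros of $F$ within distance $r$ of a point of $Z$ lie on a single irreducible component, of multiplicity one. Call this component the \emph{label} of the point. Points of $Z$ at distance at most $r/2$ have the same label. In particular, the label is constant along paths in $Z$.

\smallskip\noindent\emph{Step 2: moving to a facet.}
Call $\xi\in Z$ a \emph{facet point} of a given facet if $|\eta|=2\tau$ and $p_j\ge q$ for all vertices of that facet. We show that every zero of $F$ with $|\eta|=2\tau$ is joined in $Z$ to a facet point.

At such a zero, let $J=\{j:p_j\ge q\}$. Then $|E_J|\le(\delta+Nbq)M$, and $J$ lies in a facet by \eqref{facet}. Suppose that $|J|<n$. Then $\dim W_J^\perp\ge2$, so there is a path of real rotations which fix $W_J$ pointwise and take $\eta_\perp$ to $-\eta_\perp$. Apply them to $\xi$. They preserve $Q_k$, $|\eta|$, and the ratios of the terms of $E_J$. As long as $p_j<q$ for all $j\notin J$, the maximum $M$ is attained in $J$. During this time $|E_J|/M$ and the $p_j$, $j\in J$, stay constant.

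At the end of the path, $\eta$ has become $-\eta+O(1)$. The vertices in $J$ then have $p_j\le e^{-c\tau}$, because $P$ has positive width. So there is a first time at which some vertex outside $J$ has $p_j=q$. Stop there, add all such vertices to $J$, and repeat. After fewer than $n$ steps, $|J|=n$. Each added vertex increases $|E_J|/M$ by at most $bq$. Along the whole path, therefore, $|E|\le(\delta+3Nbq)M=\delta_0M$.

\smallskip\noindent\emph{Step 3: the facet points of one facet have the same label.}
Let $J=\{a_1,\dots,a_n\}$ be the vertex set of a facet with outer unit normal $\nu$. Write $\xi=\xi'+\xi_\nu\nu$, where $\xi'\in W_J\otimes\C$. At a facet point, $\Im\xi'=O(1)$ and $\Im\xi_\nu>0$. The equations of $Q_k$ then give $|\Re\xi'|=2\tau+O(1)$.

Conversely, fix $D$ and let $\tau$ be large. Each $\xi'$ in the region
\begin{equation}\label{region}
|\Im\xi'|\le D,\qquad\big||\Re\xi'|-2\tau\big|\le D
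\end{equation}
determines one point of $Q_k$ with $\Im\xi_\nu>0$, and this point depends continuously on $\xi'$. It satisfies $\eta=2\tau\nu+O(1)$, so $p_j=O(e^{-c\tau})$ for $j\notin J$. Hence the zeros of $E_J$ in \eqref{region} belong to $Z$. By Step~1 with $f=E_J$, every facet point is within $r/2$ of such a zero.

In the affine coordinates $z_j=-\i\xi'\cdot(a_j-a_n)+\log(c_j/c_n)$, $j<n$, the zero set of $E_J$ is
\[
H=\{z\in\C^{n-1}:1+e^{z_1}+\dots+e^{z_{n-1}}=0\}.
\]
It covers the connected manifold $\{w\in(\C\setminus0)^{n-1}:1+\sum w_j=0\}$, with deck group $\Lambda=2\pi\i\mathbb Z^{n-1}$. Since $n-1\ge2$, that manifold contains, for each $j$, a small loop on which $w_j$ winds once around zero and the other coordinates do not wind. Thus $H$ is connected.

Fix $z^*\in H$. The part of $H$ with bounded $\Re z$ is compact modulo $\Lambda$. So each of the zeros found above is joined to a point of $z^*+\Lambda$ by a path in $H$ of bounded diameter. Neighboring points of $z^*+\Lambda$ are joined in the same way. The group $\Lambda$ acts on $\xi'$ by real translations, and the sphere $|\Re\xi'|=2\tau$ is connected, again because $n-1\ge2$. Hence any two points of $z^*+\Lambda$ near this sphere are linked by a chain of neighbors at bounded distance from it. All these paths lie in \eqref{region} for a fixed $D$, and therefore in $Z$.

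\smallskip\noindent\emph{Step 4: adjacent facets have the same label.}
Let $J$ be the vertex set of a face of dimension $n-2$. Choose a bounded $\xi_\parallel\in W_J\otimes\C$ for which the numbers $c_je^{-\i\xi_\parallel\cdot a_j}$, $j\in J$, are proportional to the $n-1$ distinct solutions of $w^{n-1}=1$. Then $E_J$ vanishes on $\xi_\parallel+W_J^\perp\otimes\C$.

In orthonormal coordinates $(x,y)$ on the plane $W_J^\perp$, the equations
\[
x+\i y=s,\qquad x-\i y=(k^2-\xi_\parallel\cdot\xi_\parallel)/s
\]
complete $\xi_\parallel$ to a point of $Q_k$. For a suitable $s>1$ it has $|\eta|=2\tau$. The normal cone of the face is an angle in $W_J^\perp$, bounded by the normals of the two adjacent facets. Rotate the point so that $\eta_\perp$ bisects this angle. Then $p_j\ge b^{-2}\ge q$ for $j\in J$, and the other $p_j$ are exponentially small.

Now turn in either sense in $W_J^\perp$, and stop as in Step~2. The path lies in $Z$. The maximum $M$ stays in $J$, so $\eta$ stays within $O(1)$ of the angle. The two motions therefore end at facet points near its two sides, one for each adjacent facet.

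Any two facets of $P$ are linked by a chain of adjacent ones. So all zeros of $F$ with $|\eta|=2\tau$ have the same label. An irreducible component of $\{F=0\}$ is connected and has dimension $n-2\ge1$, so it is not compact. If it meets $\{|\eta|\le2\tau\}$, then it meets $\{|\eta|=2\tau\}$ and equals that label.
\end{proof}

\subsection{Small inclusions}
The next lemma produces far fields to which Lemma~\ref{lemma1} applies.

\begin{lemma}\label{lemma2}
Let $X_0\in\X$, and set $u_0=u_{X_0}$. Let $P$ be a polytope in the interior of $\Omega$ which contains $\supp X_0$ in its interior. Fix an integer $l\ge0$ and a compact interval $I\subset(0,\infty)$. There are $X_\eps\in\X$ converging to $X_0$ in $C^l$, a number $\mu>0$, and a continuous nowhere vanishing function $\lambda(k)$, such that the following holds. For each sufficiently large fixed $L$, with $\tau=L\log(1/\eps)$,
\begin{equation}\label{shell}
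\sup_{\xi\in\Sigma_\tau}\frac1{M(\xi)}\bigg|\frac{A_{X_\eps}[\xi,\omega]}{\lambda(k)\eps^\mu}-\sum_ju_0(a_j,\omega)e^{-\i\xi\cdot a_j}\bigg|\longrightarrow0
\end{equation}
as $\eps\to0$, uniformly in $k\in I$ and $\omega\in\Sp$.
\end{lemma}

\begin{proof}
Set $m=l+1$, $t=\eps^m$ and $B_j=B(a_j,\eps)$. We change $X_0$ only in the balls $B_j$. For a smooth $\beta$ supported in the unit ball, write $\beta_j(x)=\beta((x-a_j)/\eps)$. Let $u_\eps=u_{X_\eps}$.

By (A4), $u_\eps$ is bounded in $H^1_{\rm loc}$. So the part of \eqref{amp} coming from $\supp X_0$ is $O(\tau e^{-c\tau}M)$ on $\Sigma_\tau$, for some $c>0$. This is $o(\eps^\mu M)$ once $L>\mu/c$. It remains to compute the integral $I_j$ over $B_j$. On this ball, $e_\xi=e_\xi(a_j)(1+O(\eps\tau))$.

\smallskip\noindent\emph{Potentials.} Take $\beta$ of one sign, with $\int\beta\neq0$, and let $V_\eps=V_0+t\sum\beta_j$. In case (b), choose the sign of the class. By (A4) and elliptic regularity, $u_\eps\to u_0$ locally uniformly. Hence
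\[
I_j=t\eps^ne_\xi(a_j)\Big(u_0(a_j)\int\beta+o(1)\Big),
\]
which gives \eqref{shell} with $\mu=m+n$.

\smallskip\noindent\emph{Metrics.} A small inclusion in the metric normally radiates a dipole term, which grows with $\xi$. We arrange for it to cancel. Let $\beta_0\ne0$ be real, radial, smooth and supported in the unit ball. Set $\alpha=\Delta^{m-1}\beta_0$ and $\beta=\Delta\alpha$. In $B_j$, take the metric $\gamma^{2/(n-2)}\e$, where
\[
\gamma=1+t\beta_j+\frac{t^2}n\beta_j^2 .
\]
This perturbation is allowed in both (c) and (d). Its conductivity is the scalar $\gamma$. With $p=n/(n-2)$, its density is
\[
\rho=\gamma^p=1+pt\beta_j+\sigma t^2\beta_j^2+O(t^3),\qquad\sigma=\frac pn+\frac{p(p-1)}2>0 .
\]

The function
\[
w_j(x)=-t\eps\,\nabla u_0(a_j)\cdot(\nabla\alpha)\Big(\frac{x-a_j}\eps\Big)
\]
is supported in $B_j$ and solves $-\Delta w_j=\diver(t\beta_j\nabla u_0(a_j))$. Let $w=u_\eps-u_0-\sum w_j$. Then $w$ is outgoing, and $P_{X_\eps}w$ is supported in $\bigcup B_j$. In $B_j$ it equals
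\[
\diver\Big((\gamma-1)\nabla(u_0+w_j)-t\beta_j\nabla u_0(a_j)\Big)+k^2(\rho-1)u_0+k^2\rho w_j .
\]
The field under the divergence is $O(t\eps)$, and the other terms are $O(t)$. Since $n\ge3$, Sobolev's inequality gives $\|f\|_{L^2(B_j)}\le C\eps\|f\|_{H^1}$. Thus $\|P_{X_\eps}w\|_{H^{-1}}\le Ct\eps^{n/2+1}$. By (A4), $w=O(t\eps^{n/2+1})$ in $H^1_{\rm loc}$.

Insert $u_\eps=u_0+w_j+w$ in
\[
I_j=\int_{B_j}\big((\gamma-1)\nabla u_\eps\cdot\nabla e_\xi-k^2(\rho-1)u_\eps e_\xi\big)\,\d x .
\]
The term linear in $t$ is $t\int\beta_j(\nabla u_0\cdot\nabla e_\xi-pk^2u_0e_\xi)$. Since $\beta=\Delta^m\beta_0$, integration by parts bounds it by $Ct\eps^{n+2m}\tau^{2m+1}|e_\xi(a_j)|$, and $\eps^{2m}=t^2$. Modulo $O(t^2\eps^{n+1}\tau^{2m+1}|e_\xi(a_j)|)$, only the following three terms remain:
\begin{align*}
\frac{t^2}n\int\beta_j^2\,\nabla u_0\cdot\nabla e_\xi&\simeq\frac{t^2\eps^n}n\|\beta\|_{L^2}^2\,(\nabla u_0\cdot\nabla e_\xi)(a_j),\\
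t\int\beta_j\nabla w_j\cdot\nabla e_\xi&\simeq-t^2\eps^n\,\nabla e_\xi(a_j)\cdot\Big(\int\beta\,\nabla^2\alpha\Big)\nabla u_0(a_j),\\
-k^2\sigma t^2\int\beta_j^2u_0e_\xi&\simeq-k^2\sigma t^2\eps^n\|\beta\|_{L^2}^2\,(u_0e_\xi)(a_j).
\end{align*}
By radial symmetry, $\int\beta\,\nabla^2\alpha$ is a multiple of the identity. Its trace is $\|\beta\|^2_{L^2}$. So the first two terms cancel. This proves \eqref{shell} with $\mu=2m+n$ and $\lambda(k)=-k^2\sigma\|\beta\|_{L^2}^2$.
\end{proof}

\subsection{The generic set}

\begin{proposition}\label{prop}
There is a dense $G_\delta$ set $\G\subset\X$ such that the following hold for every $X\in\G$ and every $k>0$.
\begin{enumerate}
\item[(i)] For $\omega$ in a dense subset of $\Sp$, the function $A_X[\cdot,\omega]$ is not identically zero on $Q_k$. Its zero divisor is either empty or one irreducible hypersurface with multiplicity one.
\item[(ii)] The operator $A_X$ has infinite rank.
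\item[(iii)] If $K$ is compact and convex, and $|A_X[\xi,\omega]|\le C|\xi|e^{h_K(\eta)}$ on $Q_k\times\Sp$, then $\Omega\subset K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $(X,k,\omega)$ \emph{$R$-good} if some constant multiple of $A_X[\cdot,\omega]$ satisfies the hypotheses of Lemma~\ref{lemma1} for some $P$, $b>k$, $c_j$ and $\tau>R$, with strict inequality on $\Sigma_\tau$. By (A4), this is an open condition on $(X,k,\omega)$.

Let $R$ be a positive integer, and let $O$ be a nonempty member of a countable base of $\Sp$. Let $\mathcal U_{R,O}$ be the set of $X\in\X$ such that, for every $k\in I=[1/R,R]$,
\begin{enumerate}
\item $(X,k,\omega)$ is $R$-good for some $\omega\in O$;
\item the operator $A_X$ has rank at least $R$;
\item $|A_X[\xi,\omega]|>e^{h_\Omega(\eta)-|\eta|/R}$ for some $\omega\in\Sp$ and some $\xi\in Q_k$ with $|\eta|>R$ and $\eta/|\eta|\in O$.
\end{enumerate}
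Each condition is open in $(X,k)$, and $I$ is compact. So $\mathcal U_{R,O}$ is open.

We show that it is dense. By dilation, it suffices to approximate in $C^l$ an $X_0$ supported in the interior of $\Omega$. Take many points in general position on a strictly convex hypersurface just inside $\partial\Omega$. Their convex hull is a simplicial polytope $P$ as in Lemma~\ref{lemma2}. We can arrange that it has $N\ge R$ vertices and that $h_P(\eta)\ge h_\Omega(\eta)-|\eta|/(2R)$.

For each $k$, the functions $u_0(a_j,\cdot)$ are real analytic and linearly independent on $\Sp$. Indeed, $u_0(a_j,-\theta)$ is a fixed multiple of the far field of the outgoing Green function of $P_{X_0}$ with pole $a_j$. Suppose that a combination of these far fields vanishes. By Rellich's lemma and unique continuation, the same combination of Green functions vanishes outside the convex hull of $\supp X_0$, away from the poles. Its singularities at the poles force all coefficients to be zero.

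We can therefore choose $\omega_0\in O$ and $\omega_1,\dots,\omega_N\in\Sp$ with
\[
u_0(a_j,\omega_0)\ne0\ \text{ for all }j,\qquad\det\big(u_0(a_j,\omega_i)\big)_{i,j=1}^N\ne0 .
\]
These conditions persist for nearby $k$. Finitely many choices thus cover $I$, with uniform bounds. Let $X_\eps$ be as in Lemma~\ref{lemma2}, with $L>\mu R$ large. For small $\eps$, \eqref{shell} gives (1) with $\omega=\omega_0$.

Next, let $\nu$ be a unit vector in the interior of the normal cone of $a_j$, and let $\xi\in Q_k$ have $\eta=2\tau\nu$. Then \eqref{shell} gives
\[
\frac{e^{\i\xi\cdot a_j}A_{X_\eps}[\xi,\omega]}{\lambda(k)\eps^\mu}\longrightarrow u_0(a_j,\omega).
\]
Using one such $\xi$ for each $j$, we see that the functions $A_{X_\eps}[\cdot,\omega_i]$ are linearly independent. This is (2). Finally, $O$ contains such a $\nu$ for some $j$. Taking $\omega=\omega_0$ and using $\eps^\mu=e^{-\mu\tau/L}$, we get (3). So $X_\eps\in\mathcal U_{R,O}$ for small $\eps$.

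Let $\G$ be the intersection of all $\mathcal U_{R,O}$, and fix $X\in\G$ and $k>0$. For each $R$, the set of $\omega$ for which $(X,k,\omega)$ is $R$-good is open and dense. By Baire's theorem, a dense set of $\omega$ is good for all $R$. For these $\omega$, Lemma~\ref{lemma1} applies with arbitrarily large $\tau$, which proves (i). Property (ii) follows from (2). For (iii), let $R\to\infty$ in (3) while $O$ shrinks to a point $\nu$. We get $h_K(\nu)\ge h_\Omega(\nu)$ for every $\nu$.
\end{proof}

\subsection{Completion of the proof}
We need a version of Hadamard's theorem on $\C\setminus0$.

\begin{lemma}\label{lemma3}
Let $f\not\equiv0$ and $\psi$ be holomorphic on $\C\setminus0$. If both $f$ and $e^\psi f$ are bounded by $Ce^{C(|z|+1/|z|)}$, then $\psi=\psi_{-1}z^{-1}+\psi_0+\psi_1z$.
\end{lemma}

\begin{proof}
The mean of $\log|f|$ over $|z|=r$ is convex in $\log r$, so it is at least $-C(1+|\log r|)$. Together with the upper bound, this shows that the mean of $\big|\log|f|\big|$ is $O(r+1/r)$. The same holds for $e^\psi f$, and hence the mean of $|\Re\psi|$ is $O(r+1/r)$. The Laurent coefficients of $\psi$ therefore satisfy $\psi_jr^j+\overline{\psi_{-j}}r^{-j}=O(r+1/r)$. Letting $r\to\infty$ gives $\psi_j=0$ for $|j|\ge2$.
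\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $k$, and write $A=A_X$ and $\tilde A=A_{\tilde X}$. By analyticity, \eqref{data} holds on all of $\Sp\times\Sp$.

Let $\omega$ be as in Proposition~\ref{prop}(i). Set $F=A(\cdot,\omega)$ and $\tilde F=\tilde A(\cdot,\omega)$ on $Q_1$, and write $F^\sharp(\theta)=\overline{F(\bar\theta)}$. The identity $FF^\sharp=\tilde F\tilde F^\sharp$ holds on the real sphere, hence on $Q_1$. Let $D$ and $\tilde D$ be the zero divisors of $F$ and $\tilde F$. Then
\[
\tilde D+\overline{\tilde D}=D+\overline D .
\]
Since $D$ is empty or irreducible with multiplicity one, $\tilde D=D$ or $\tilde D=\overline D$. One of these holds for a set of $\omega$ which is dense in some open set. If it is the second, replace $\tilde A$ by $-\overline{\tilde A}$. We may thus assume that $\tilde D=D$ for such a set of $\omega$, and we have to prove the first alternative in \eqref{alt}.

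For these $\omega$ we have $\tilde F=e^{\i\varphi}F$, where $\varphi$ is holomorphic on the simply connected $Q_1$ and real on the sphere. For orthonormal $e_1,e_2$, consider the complex great circle
\[
\theta(z)=\frac{z+z^{-1}}2\,e_1+\frac{z-z^{-1}}{2\i}\,e_2 .
\]
If $F(e_1)\ne0$, then (A2) and Lemma~\ref{lemma3} show that $\varphi$ is a trigonometric polynomial of degree at most one on this circle. By continuity, this holds on every great circle. So the even part of $\varphi$ is constant. Its odd part, extended to be homogeneous of degree one, is linear on each plane, and hence linear. Thus $\varphi$ is affine in $\theta$.

Take a local real analytic branch of $-\i\log(\tilde A/A)$. It is affine in $\theta$ for a dense set of $\omega$, hence for all $\omega$ in an open set $O$. Continuing in $\theta$, we obtain
\[
\tilde A(\theta,\omega)=e^{\i(y(\omega)\cdot\theta+c(\omega))}A(\theta,\omega),\qquad\theta\in\Sp,\ \omega\in O,
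\]
with $y$ and $c$ real analytic. By the reciprocity in (A1), the phase is also affine in $\omega$ when $\theta\in-O$. Comparing the two expressions on an open subset of $(-O)\times O$ where $A\ne0$, we see that $y$ and $c$ are affine there. By analyticity,
\[
\tilde A=e^{\i(\theta\cdot B\omega+y\cdot\theta+y'\cdot\omega+c)}A\qquad\text{on }Q_1\times Q_1,
\]
with a constant real matrix $B$ and real constants $y,y',c$.

Apply Lemma~\ref{lemma3} along $(\theta(z),\omega(z))$, where $\omega(z)$ is the circle built from orthonormal $f_1,f_2$ and $A(e_1,f_1)\ne0$. The coefficient of $z^2$ gives
\[
(e_1-\i e_2)\cdot B(f_1-\i f_2)=0 .
\]
By continuity this holds for all frames. Null vectors span $\C^n$, so $B=0$. Reciprocity now gives $y'=-y$, and we write $y=-kx_0$.

Multiplying a kernel by $e^{\i y\cdot(\theta-\omega)}$ is a unitary conjugation. So both $I-\i c_kA$ and $I-\i c_ke^{\i c}A$ are unitary. The compact normal operator $-\i c_kA$ has infinite rank, so it has infinitely many distinct eigenvalues. All of them lie on both circles $|1+\lambda|=1$ and $|1+e^{\i c}\lambda|=1$. Hence $e^{\i c}=1$, which proves \eqref{alt}.

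Let $K$ be the convex hull of $\supp\tilde X$. By (A3) for $\tilde X$ and \eqref{alt}, the hypothesis of Proposition~\ref{prop}(iii) holds with the set $K-x_0$ in the first case and $x_0-K$ in the second. This gives the stated inclusions. Suppose finally that $K\subset\Omega$. In the first case $x_0=0$. In the second, $x_0-\Omega\subset\Omega$, and comparing volumes shows that $\Omega$ is centrally symmetric.
\end{proof}

\section{Proof of Corollary~\ref{cor}}
In (a), (c) and (d), Theorem~\ref{thm1} gives $S_{\tilde X}(k)=S_X(k)$ at each energy where \eqref{data} holds.

Part (a) then follows from the theorem that a real bounded compactly supported potential in $\R^n$, $n\ge3$, is determined by its scattering amplitude at one positive energy \cite{No88,Ra88}.

For (c), choose a ball $B$ containing $\Omega$ in its interior. The corollary in \cite[Section~1]{MS26} states the following. Let $g=e^{2c}\e$ with $c\in C_0^\infty(B)$. Every smooth metric which equals $\e$ outside $B$, is sufficiently close to $g$ in $H^s$, and has the same scattering matrix at $k$, is a pullback of $g$ by a diffeomorphism equal to the identity outside $B$. This proves (c).

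In (d), the scattering matrices agree for all $k>0$, by analyticity in $k$. As in \cite[Section~3]{MS26}, the Dirichlet-to-Neumann maps of a large ball then agree at every positive energy which is not a Dirichlet eigenvalue. Their poles and residues are the boundary spectral data. These determine a smooth metric up to a diffeomorphism fixing the boundary \cite{BK92,KKL01}. Both metrics are Euclidean near the boundary, so this diffeomorphism is the identity there and extends to $\R^n$.

For (b), we exclude the second alternative in \eqref{alt}. Let $V\ge0$, and let $R_0$ be the free outgoing resolvent. The Lippmann--Schwinger equation gives
\[
A_X=H^*\big(I+V^{1/2}R_0V^{1/2}\big)^{-1}H,\qquad Hf=V^{1/2}\int_{\Sp}e^{\i k\omega\cdot x}f(\omega)\,\d\omega .
\]
The middle factor is the identity plus a compact operator. So $\Re\langle A_Xf,f\rangle\ge0$ on a subspace of finite codimension. Since $A_X$ is normal, only finitely many of its eigenvalues have negative real part. The same holds for $A_{\tilde X}$.

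In the second alternative, the eigenvalues of $A_{\tilde X}$ are the numbers $-\bar\lambda$, where $\lambda$ runs over those of $A_X$. All but finitely many $\lambda$ would then be purely imaginary. The circle $|1-\i c_k\lambda|=1$ has only two such points, so $A_X$ would have finite rank. This contradicts Proposition~\ref{prop}(ii). The case $V\le0$ is the same with the signs reversed. Thus the first alternative holds, and \cite{No88,Ra88} give $\tilde V=V(\cdot-x_0)$.\qed

\section{Proof of Theorem~\ref{thm2}}
Let $n=3$ and $z=\i k$. Let $t(z,\theta,\omega)$ be the kernel of $S(k)-I$ for $V$, and let $\tilde t$ be that for $\tilde V$. Both are meromorphic in $z\in\C$, and real for real $z$ \cite[Chapter~3]{DZ19}. Write
\[
t^\dagger(z,\theta,\omega)=t(-z,\omega,\theta),\qquad h(z,\theta,\omega)=\int_{\mathbb S^2}t(z,\theta,\sigma)\,t^\dagger(z,\sigma,\omega)\,\d\sigma,
\]
and define $\tilde t^\dagger$ and $\tilde h$ in the same way. Unitarity and the equality of the cross sections continue analytically to
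\begin{equation}\label{unit}
t+t^\dagger+h=0,\qquad\tilde t+\tilde t^\dagger+\tilde h=0,\qquad\tilde t(z)\tilde t(-z)=t(z)t(-z).
\end{equation}

By assumption, $t=t_1z+O(z^2)$ with a real constant $t_1\ne0$. The last identity in \eqref{unit} gives $\tilde t=\pm t_1z+O(z^2)$. If the sign is negative, replace $\tilde t(z)$ by $\tilde t(-z)$, which preserves \eqref{unit}. We show below that this case does not occur. Near $z=0$ we can now write $\tilde t=e^\varphi t$, where $\varphi$ is odd in $z$ and has real Taylor coefficients. We claim that
\begin{equation}\label{cocycle}
\varphi(\theta,\omega)+\varphi(\omega,\sigma)+\varphi(\sigma,\theta)=0 .
\end{equation}

Suppose that $\varphi=z^jd(\theta,\omega)+O(z^{j+2})$ with $j$ odd. Write $\varphi^\top(\theta,\omega)=\varphi(\omega,\theta)$. Then $\tilde t^\dagger=e^{-\varphi^\top}t^\dagger=-e^{-\varphi^\top}(t+h)$, so \eqref{unit} gives
\begin{equation}\label{key}
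\big(e^{\varphi+\varphi^\top}-1\big)t=h-e^{\varphi^\top}\tilde h .
\end{equation}
We have $h=-4\pi t_1^2z^2+O(z^3)$ and
\[
\tilde h-h=t_1^2z^{j+2}\int_{\mathbb S^2}\big(d(\omega,\sigma)-d(\theta,\sigma)\big)\,\d\sigma+O(z^{j+3}).
\]
So the right side of \eqref{key} is $O(z^{j+2})$, and $\varphi+\varphi^\top=O(z^{j+1})$. This function is odd in $z$, while $j+1$ is even. It is therefore $O(z^{j+2})$, and the left side of \eqref{key} is $O(z^{j+3})$. The coefficient of $z^{j+2}$ on the right must vanish, which means that
\[
d(\omega,\theta)=f(\omega)-f(\theta),\qquad f(\theta)=\frac1{4\pi}\int_{\mathbb S^2}d(\theta,\sigma)\,\d\sigma .
\]

Multiply $\tilde t$ by $e^{-z^j(f(\theta)-f(\omega))}$. For real $k$ this is a unitary conjugation by a multiplication operator, so it preserves \eqref{unit}. It does not change the left side of \eqref{cocycle}, and it makes $\varphi=O(z^{j+2})$. By induction, the left side of \eqref{cocycle} vanishes to infinite order at $z=0$. This proves the claim.

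By \eqref{cocycle}, $\varphi(\theta,\omega)=\psi(\theta)-\psi(\omega)$ with $\psi=\varphi(\cdot,\sigma_0)$ for any fixed $\sigma_0$. So the operators with kernels $t$ and $\tilde t$ are similar for small $z$. Suppose that we had replaced $\tilde t(z)$ by $\tilde t(-z)$. Then $\det S(k)=\det\tilde S(-k)$ for small $k$, and hence for all $k\in\C$. The function $\det\tilde S$ has finitely many poles in $\Im k>0$. With finitely many exceptions, the resonances of $V$ are poles of $\det S$ in $\Im k<0$ \cite[Chapter~3]{DZ19}. So $V$ would have finitely many resonances. But every nonzero real $V\in C_0^\infty(\R^3)$ has infinitely many \cite{SZ95}. Hence no replacement was made.

It follows from \eqref{cocycle} and analyticity that, for every $k>0$, the product
\[
A(k,\theta_1,\theta_2)\,A(k,\theta_2,\theta_3)\,A(k,\theta_3,\theta_1)
\]
is the same for $V$ and $\tilde V$. Let $p_1,p_2,p_3\in\R^3$ be non-collinear. They lie on a circle with some center $p_0$, radius $r$ and unit normal $\nu$. Set
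\[
k\theta_i=p_i-p_0+\sqrt{k^2-r^2}\,\nu .
\]
As $k\to\infty$, the Born approximation gives $A(k,\theta_i,\theta_j)\to\widehat V(p_i-p_j)$, and likewise for $\tilde V$. Let $\chi$ be the quotient of the Fourier transform of $\tilde V$ by that of $V$. On the dense open sets where the expressions are defined, we obtain
\[
|\chi|=1,\qquad\chi(p)\chi(q)\chi(-p-q)=1 .
\]
The logarithmic derivative in $p$ shows that $\nabla\chi/\chi$ takes the same value at $p$ and at $-p-q$, so it is constant. Since both Fourier transforms are analytic, $\chi=Ce^{-\i p\cdot x_0}$ with $x_0\in\R^3$ and $C^3=1$. Both potentials are real, so $C$ is real. Thus $C=1$ and $\tilde V=V(\cdot-x_0)$.\qed

\end{document}
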